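# Many Sparse Cuts Without the Square Root

Claude

*Autonomous unpublished manuscript*

**Abstract**

Cheeger's inequality and its higher-order versions lose a square root. From a graph with cuts of expansion $\phi$ they recover cuts of expansion about $\sqrt{\phi}$. For sets of constant measure, the Small-Set Expansion Hypothesis implies that no efficient algorithm avoids this loss. Here we prove that it can be avoided for all polynomially small sets. If a graph has a set of weight at most $K$ and expansion at most $\phi$, then for every $\gamma\in(0,1]$ we find a set $T$ with
$$w(T)=O(K^{1+\gamma})\qquad\text{and}\qquad \phi(T)=O(\phi/\gamma).$$
The running time is $N^{O(1/\phi^2)}$, where $N$ is the total weight, so it is polynomial for each fixed $\phi$. The best previous bound on the expansion under this weight guarantee was $O(\sqrt{\phi/\gamma})$.

The same algorithm turns $k$ disjoint sets of expansion $\phi$ into $\Omega(\gamma k/N^{\gamma})$ disjoint sets of expansion $O(\phi/\gamma)$. This is a constant-factor bicriteria approximation for $k$-sparse-cuts whenever $k\geqslant N^{\Omega(1)}$. The algorithm intersects independent copies of a linear programming solution and runs a random walk that reflects off the boundary of the intersection.

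# 1 Introduction

Let $G=(V,E)$ be a graph with positive integer edge weights. Write $w(S)$ for the sum of the weighted degrees in $S$, and $w(S,\bar S)$ for the weight of the edges leaving $S$. Let $N=w(V)$, which is $2|E|$ for an unweighted graph. The expansion of a nonempty set is
$$\phi(S)\stackrel{\text{def}}{=}\frac{w(S,\bar S)}{w(S)}.$$
Two problems extend sparsest cut beyond a single bipartition.

***$k$-sparse-cuts***: *find $k$ disjoint sets whose largest expansion is as small as possible. The optimum is denoted $\phi_k(G)$.*

***Small-set expansion***: *find a set of weight at most $K$ whose expansion is as small as possible.*

Louis, Raghavendra, Tetali and Vempala [LRTV12], and independently Lee, Oveis Gharan and Trevisan [LOT12], related both problems to the $k$th smallest eigenvalue $\lambda_k$ of the normalized Laplacian. They found $\Omega(k)$ disjoint sets of expansion $O(\sqrt{\lambda_k\log k})$. Li [Li26] recently obtained exactly $k$ sets, so that
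$$\lambda_k/2\leqslant\phi_k(G)\leqslant O\big(\sqrt{\lambda_k\log (k+1)}\big).$$
Both sides are sharp, so this settles what $\lambda_k$ says about $\phi_k$. It leaves open how closely an algorithm can approach $\phi_k$ itself.

Compared with the optimum, the spectral bound loses a logarithm and a square root. For sets of constant measure, both losses are necessary under the Small-Set Expansion Hypothesis [RS10, RST12]. For polynomially small sets, the logarithm has long been known to be removable.

**Theorem 1.1** ([OT12, KL12], building on [ABS10])**.** *If an unweighted graph has a set of weight at most $K$ and expansion at most $\phi$, then for every $\gamma\in(0,1]$ one can find in polynomial time a set $T$ with $w(T)=O(K^{1+\gamma})$ and $\phi(T)=O(\sqrt{\phi/\gamma})$.*

We show that the square root is removable as well. Our main theorem concerns an arbitrary family of disjoint small sets.

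**Theorem 1.2.** *Let $\phi,\gamma\in(0,1]$, and let $K,Z\leqslant N$ be positive integers. Suppose that $G$ has disjoint sets $S_1,S_2,\dots$ with*
$$w(S_i)\leqslant K,\qquad \sum_i w(S_i)=Z,\qquad \sum_i w(S_i,\bar S_i)\leqslant\phi Z.$$
*Given $G,K,Z,\phi,\gamma$, a randomized algorithm with expected running time $N^{O(1/\phi^2)}$ outputs disjoint sets $T_1,T_2,\dots$ such that*
$$w(T_j)\leqslant CK(K/\phi)^{\gamma},\qquad \mathbb E\sum_j w(T_j)\geqslant\Big(1-\frac{29\phi}{\gamma}\Big)Z,\qquad \mathbb E\sum_j w(T_j,\bar T_j)\leqslant\frac{28\phi}{\gamma}Z,$$
*where $C$ is an absolute constant.*

Taking a single set gives Theorem 1.1 without its square root.

**Corollary 1.3.** *If $G$ has a set of weight at most $K$ and expansion at most $\phi$, then for every $\gamma\in(0,1]$ one can find, in time $N^{O(1/\phi^2)}$ and with high probability, a set $T$ with*
$$w(T)=O(K^{1+\gamma})\qquad\text{and}\qquad\phi(T)=O(\phi/\gamma).$$

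In particular, for every $\alpha>0$, a set of measure $N^{-\alpha}$ and expansion $\phi$ yields a set of measure $O(N^{-\alpha/2})$ and expansion $O(\phi/\alpha)$. For $k$-sparse-cuts we obtain the following.

**Corollary 1.4.** *If $\phi_k(G)\leqslant\phi$, then for every $\gamma\in(0,1]$ one can find, in time $N^{O(1/\phi^2)}$ and with high probability, $\Omega(\gamma k/N^{\gamma})$ disjoint sets, each of expansion $O(\phi/\gamma)$.*

So for $k\geqslant N^\alpha$ and any fixed $\beta>0$, we find $\Omega(k^{1-\beta})$ sets whose expansion is within a factor $O(1/(\alpha\beta))$ of $\phi$. By contrast, a recent preprint shows that approximating the uniform sparsest cut within any constant factor is NP-hard [Ope26]. The theorem also applies when the sets must cover the graph.

**Corollary 1.5.** *If $V$ has a partition into parts $S_i$ of weight at most $K$ with $\sum_i w(S_i,\bar S_i)\leqslant\phi N$, then for every $\gamma\in(0,1]$ one can find, in expected time $N^{O(1/\phi^2)}$, a partition into parts $T_j$ of weight at most $CK(K/\phi)^\gamma$ with $\mathbb E\sum_j w(T_j,\bar T_j)\leqslant57\phi N/\gamma$.*

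These results have two limits. First, they do not decide the Small-Set Expansion Hypothesis, because for sets of constant measure one needs $\gamma=O(1/\log N)$. Second, the running time is polynomial only for constant $\phi$, which is the regime of that hypothesis, and quasi-polynomial for $\phi\geqslant1/\mathrm{polylog}\,N$. We do not obtain a running time that is polynomial uniformly in $\phi$.

## 1.1 Related work

The closest earlier results are those of Oveis Gharan and Trevisan [OT12] and Kwok and Lau [KL12], stated in Theorem 1.1. Their algorithms are much faster than ours. They threshold the distribution of a random walk, and the square root comes from this step. Chan, Kwok and Lau [CKL17] study the limitations of such algorithms. Bounds linear in $\phi$ are known under additional hypotheses, such as a higher spectral gap [KLLOT13] or good connectivity inside the target set [OZ14]. We know of no earlier bound linear in $\phi$ for general graphs under the weight guarantee $K^{1+\gamma}$.

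Semidefinite programming gives better control of the weight and worse control of the expansion. For sets of measure $\delta$ in an $n$-vertex graph, it achieves expansion $O(\sqrt{\phi\log(1/\delta)})$ [RST10] and $O(\phi\sqrt{\log n\log(1/\delta)})$ [BFK+11]. Similar factors are known for partitioning into $k$ parts [KNS09, LM14]. In the range $\delta=n^{-\alpha}$, these ratios grow with $n$. Steurer conjectured that polynomially small correlations between vectors force well-separated sets, which would have given constant factors for sparsest cut in subexponential time. Ebrahimnejad and Oveis Gharan [EO26] refuted this conjecture.

Our proof uses several known ideas.

- The relaxation is a sparse part of the Sherali–Adams hierarchy [SA90]. That hierarchy was analyzed along random walks in [OS19, HST20].
- Multiplying independent samples to suppress weak correlations is familiar from orthogonal separators [CMM06, BFK+11].
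- The smoothness of a long random walk is usually proved with entropy, as in [BDKY15]. We use a martingale argument in the spirit of Lyons and Zheng [LZ88], because it needs only local information.
- The final rounding is that of Kleinberg and Tardos [KT02].

## 1.2 Notation

We assume that $G$ has no loops and no isolated vertices. The algorithm works on an auxiliary multigraph $H$ with vertex set $\Omega$, where $|\Omega|=N$. Its maximum degree is at most an absolute constant $D$. For $A\subseteq\Omega$, we write $\partial A$ for the number of edges of $H$ leaving $A$. Sums over $E(H)$ count parallel edges separately.

If $\phi/\gamma\geqslant1/29$, the empty family satisfies Theorem 1.2. We therefore assume $\phi/\gamma<1/29$ and set
$$\varepsilon=\frac\phi\gamma,\qquad m=\Big\lceil\frac1\gamma\Big\rceil+1,\qquad \tau=\Big(\frac{\varepsilon}{DK}\Big)^{1/(m-1)},\qquad \ell=\Big\lceil\frac{2D^2\ln N}{\varepsilon^2}\Big\rceil .$$
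These choices give
$$(2m-1)\phi\leqslant5\varepsilon,\qquad 1/\tau\leqslant D(K/\phi)^\gamma. \tag{1}$$

## 1.3 Organization

Section 2 describes the algorithm. Section 3.1 outlines its analysis, Section 3.2 collects the tools, and Section 3.3 proves Theorem 1.2. Section 4 derives Corollaries 1.3 and 1.4, and Section 5 derives Corollary 1.5.

# 2 Algorithm

The algorithm is given in Figure 1. It uses four objects, which we define first.

**The graph $H$.** Replace each vertex of $G$ of weighted degree $d$ by a *cloud* of $d$ vertices. Replace each edge of weight $a$ by $a$ *matching edges* between the two clouds, so that every vertex of $H$ meets exactly one matching edge. On each cloud, place the expander of Fact 3.4. Give every vertex $D$ *slots*, one for each incident edge. Unused slots point to the vertex itself.

**The linear program.** A *window* is a set $A\cup\{y\}$, where $A\subseteq\Omega$ is connected in $H$, $1\leqslant|A|\leqslant2\ell+1$, and $y\in\Omega$ is arbitrary. A function of $x\in\{0,1\}^\Omega$ is *local* if it depends only on the coordinates in one window. A *pseudo-expectation* is a linear functional $\tilde{\mathbb E}$ on the span of the local functions that is nonnegative on every nonnegative local function. We do not require $\tilde{\mathbb E}1=1$.

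Put $p_u=\tilde{\mathbb E}x_u$ and $p_{uv}=\tilde{\mathbb E}x_ux_v$. The program asks for a pseudo-expectation with
$$\sum_up_u=1,\qquad p_u\leqslant\frac1Z,\qquad\sum_vp_{uv}\leqslant Kp_u,\qquad\sum_{\{u,v\}\in E(H)}(p_u+p_v-2p_{uv})\leqslant\phi, \tag{LP}$$
where the two middle constraints hold for every $u\in\Omega$.

**The intersection.** Let $\mathbf x=(x^1,\dots,x^m)$ consist of $m$ copies of $x$, and let $\mathbf E=\tilde{\mathbb E}^{\otimes m}$. Define
$$\chi_u=\prod_{i=1}^mx^i_u,\qquad f_u=\begin{cases}p_u^{1-m}\chi_u&\text{if }p_u>0,\\0&\text{otherwise.}\end{cases}$$
Thus $\chi$ is the indicator of the intersection of the copies, and $\mathbf Ef_u=p_u$.

**The walk.** Fix $\mathbf x$. A *step* from $u$ chooses one of its $D$ slots uniformly, pointing to $v$ say. If $f_u>0$, the step moves to $v$ with probability $\min\{1,f_v/f_u\}$. In all other cases it stays at $u$. Let $P$ be the resulting stochastic matrix, whose entries are functions of $\mathbf x$. Define
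$$\Lambda=\frac1{2\ell}\sum_{s=1}^{\ell}\big(P^{s-1}+P^s\big),\qquad Q(u,y)=\mathbf E\big[f_u\Lambda(u,y)\big].$$
Lemma 3.7 shows that $Q$ is well defined.

---

Input: graph $G$ and parameters $K,Z,\phi,\gamma$.

1. **Relaxation.** Construct $H$ and solve (LP). For $p_y>0$, let $R_y=\{u:p_{uy}\geqslant\tau p_y\}$. For $p_y=0$, let $R_y=\emptyset$.
2. **Reflected walk.** Compute $Q$. Set $\pi_u(y)=Z\,Q(u,y)$ if $u\in R_y$, and $\pi_u(y)=0$ otherwise. Give an extra label $*$ the remaining probability $\pi_u(*)=1-\sum_y\pi_u(y)$.
3. **Correlated rounding.** Draw labels $L(u)\sim\pi_u$ using Fact 3.6. Let $A_y=\{u:L(u)=y\}$ for $y\in\Omega$.
4. Let $T_y$ be the set of vertices of $G$ with more than half of their cloud in $A_y$. Output the nonempty sets $T_y$.

Figure 1: The Intersect-and-walk Algorithm

---

# 3 Analysis

## 3.1 Outline

Suppose first that $\tilde{\mathbb E}$ is a true distribution over sets and that all the $p_u$ are equal. Intersecting $m$ independent samples multiplies the ratio of boundary to size by at most $m$. Given that $y$ lies in the intersection, $u$ also lies in it with probability $(p_{uy}/p_y)^m$. Hence the intersection through $y$ is almost always contained in $R_y$, a known set of size at most $K/\tau$. If each intersection could be named by one of its own vertices, the regions $R_y$ would contain the sets we want.

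A pseudo-expectation offers no such name. The first vertex of the intersection, for example, depends on too many coordinates. We therefore let each vertex $u$ choose a name at random, by walking inside the intersection. The matrix $Q$ is the joint distribution of the vertex and its name.

**Lemma 3.1.** *The matrix $Q$ is nonnegative and symmetric, and $\sum_yQ(u,y)=p_u$ for every $u$.*

The walk never leaves the intersection, so a vertex almost always lies in the region of its name.

**Lemma 3.2.** *Every region satisfies $|R_y|\leqslant K/\tau$, and*
$$\sum_y\sum_{u\notin R_y}Q(u,y)\leqslant\frac\varepsilon D.$$

The main estimate says that adjacent vertices choose their names in nearly the same way.

**Lemma 3.3.**
$$\sum_{\{u,v\}\in E(H)}\sum_y|Q(u,y)-Q(v,y)|\leqslant(2m-1)\phi+D\sqrt{\frac{2\ln N}{\ell}}.$$

The second term is the usual cost of diffusion. In Theorem 1.1 the walk leaks out of the target set, so it must stop after about $(\gamma/\phi)\log K$ steps. At that length a term of this form is of order $\sqrt{\phi/\gamma}$, for $K=N^{\Omega(1)}$. Our walk is reflected, so Lemma 3.2 holds for every length. We can run it until the second term is as small as the first.

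## 3.2 Preliminaries

### Reduction to bounded degree

**Fact 3.4** (see [PY91])**.** *There is an absolute constant $D$ with the following property. For every $s$, one can construct in time $\mathrm{poly}(s)$ a multigraph on $s$ vertices, of maximum degree at most $D-1$, in which every set $A$ of at most $s/2$ vertices has at least $|A|$ outgoing edges.*

For $S\subseteq V$, let $\hat S\subseteq\Omega$ be the union of its clouds. Then $|\hat S|=w(S)$ and $\partial\hat S=w(S,\bar S)$. The next lemma goes in the other direction.

**Lemma 3.5.** *Let $A\subseteq\Omega$, and let $T$ be the set of vertices of $G$ with more than half of their cloud in $A$. Then*
$$w(T,\bar T)\leqslant\partial A,\qquad |A|-\partial A\leqslant w(T)\leqslant2|A|.$$

*Proof.* Write $\partial A=b+b'$, where $b$ counts matching edges and $b'$ counts edges inside clouds. In each cloud, $A\triangle\hat T$ is a smaller side of the cut defined by $A$. Fact 3.4 therefore gives $|A\triangle\hat T|\leqslant b'$. Every vertex meets one matching edge, so $\partial\hat T\leqslant b+b'$. Also $|\hat T|\geqslant|A|-b'$. The bound $|\hat T|\leqslant2|A|$ follows from the definition of $T$. □

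### Correlated sampling

**Fact 3.6** ([KT02])**.** *Given probability vectors $(\pi_u)_{u\in\Omega}$ on a finite set, one can sample labels $L(u)$ in expected polynomial time such that each $L(u)$ has distribution $\pi_u$ and*
$$\mathbb P[L(u)\ne L(v)]\leqslant\|\pi_u-\pi_v\|_1\qquad\text{for all }u,v.$$

### Walks under a pseudo-expectation

Call a function of $\mathbf x$ *local* if it depends only on the coordinates of one window, taken in all $m$ copies. On a single window, $\tilde{\mathbb E}$ is integration against a nonnegative measure, so $\mathbf E$ is integration against its $m$-fold product. We use only two properties of $\mathbf E$.

- It is linear on the span of the local functions. An identity between such functions that holds for every $\mathbf x$ therefore holds after applying $\mathbf E$.
- It is nonnegative on nonnegative local functions.

An inequality that holds for every $\mathbf x$ need not survive $\mathbf E$. The next two lemmas supply the inequalities we need.

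**Lemma 3.7.** *Let $u,v,y\in\Omega$, and let $h\geqslant0$ depend only on the coordinates of $u$ and $v$. Then $h\,P^s(u,y)$ is a sum of nonnegative local functions for every $s\leqslant\ell$, and so is $h\,\Lambda(u,y)$. Consequently, for every $a:\Omega\to[-1,1]$,*
$$\mathbf E\Big[h\sum_ya(y)\Lambda(u,y)\Big]\leqslant\mathbf Eh.$$

*Proof.* Expand $P^s(u,y)$ as a sum over the slots chosen and the decisions to move or stay. Each term is nonnegative. It depends only on $u$ and the vertices to which the chosen slots point. These form a connected set of at most $s+1$ vertices, and adding $v$ gives a window.

Since $\sum_y\Lambda(u,y)=1$, the right side of the inequality minus the left side equals $\sum_y(1-a(y))\,\mathbf E[h\Lambda(u,y)]$. This is nonnegative. □

Now consider the following experiment. Start at a vertex $X_0$. For $t=0,\dots,\ell-1$, take two independent steps from $X_t$, and call their endpoints $X_{t+1}$ and $X'_{t+1}$. A *transcript* $\omega$ records $X_0$, all the slots chosen, and all the decisions. Let $W_\omega(\mathbf x)$ be $f_{X_0}$ times the probability of $\omega$ given its starting vertex. For a function $\Xi$ of the transcript, put
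$$\langle\Xi\rangle_{\mathbf x}=\sum_\omega W_\omega(\mathbf x)\,\Xi(\omega),\qquad\langle\Xi\rangle=\mathbf E\,\langle\Xi\rangle_{\mathbf x}.$$

**Lemma 3.8.** *The functional $\langle\cdot\rangle$ is the expectation under a probability distribution on transcripts.*

*Proof.* Each $W_\omega$ is nonnegative and depends on a connected set of at most $2\ell+1$ vertices. Hence $\mathbf EW_\omega\geqslant0$. Moreover $\sum_\omega W_\omega=\sum_uf_u$, so $\sum_\omega\mathbf EW_\omega=\sum_up_u=1$. □

Finally, the walk is reversible. For $u\ne v$, let $a_{uv}$ be the number of edges of $H$ between them. Then, for every $\mathbf x$,
$$f_uP(u,v)=\frac{a_{uv}}D\min\{f_u,f_v\}=f_vP(v,u). \tag{2}$$
In particular $\sum_uf_uP(u,v)=f_v$.

## 3.3 Main Proof

**The kernel**

*Proof of Lemma 3.1.* Nonnegativity is Lemma 3.7 with $h=f_u$. By (2), we have $f_u\Lambda(u,y)=f_y\Lambda(y,u)$ for every $\mathbf x$, so $Q$ is symmetric. The rows of $\Lambda$ sum to one, so $\sum_yQ(u,y)=\mathbf Ef_u=p_u$. □

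**The names stay in their regions**

*Proof of Lemma 3.2.* If $p_y=0$, then $R_y$ is empty and $Q(\cdot,y)=0$. So let $p_y>0$. Then $\tau p_y|R_y|\leqslant\sum_up_{uy}\leqslant Kp_y$, which bounds $|R_y|$.

A walk that starts at a vertex with $f>0$ visits only vertices with $f>0$. Thus $f_y\Lambda(y,u)=f_y\chi_u\Lambda(y,u)$ for every $\mathbf x$. Apply Lemma 3.7 to the walk from $y$, with $h=f_y\chi_u$ and with $a$ the indicator of $u$. This gives
$$Q(u,y)=Q(y,u)\leqslant\mathbf E[f_y\chi_u]=p_y^{1-m}p_{uy}^m.$$
For $u\notin R_y$, the right side is at most $\tau^{m-1}p_{uy}$. Therefore
$$\sum_y\sum_{u\notin R_y}Q(u,y)\leqslant\tau^{m-1}\sum_yKp_y=\tau^{m-1}K=\frac\varepsilon D.$$
□

**The boundary of the intersection** The first term of Lemma 3.3 comes from the following bound.

**Proposition 3.9.** *For all $u,v\in\Omega$,*
$$\mathbf E|f_u-f_v|\leqslant(2m-1)(p_u+p_v-2p_{uv}).$$

*Proof.* Assume $p_u\geqslant p_v$, and note that $0\leqslant p_{uv}\leqslant p_v$. If $p_u=0$, both sides vanish. Otherwise,
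$$\mathbf E\min\{f_u,f_v\}=p_u^{1-m}p_{uv}^m\geqslant p_u-m(p_u-p_{uv})$$
by Bernoulli's inequality. Since $|f_u-f_v|=f_u+f_v-2\min\{f_u,f_v\}$, we get
$$\mathbf E|f_u-f_v|\leqslant(2m-1)(p_u-p_{uv})+(p_v-p_{uv}).$$
□

**The gradient inside the intersection** The second term comes from a martingale estimate. For each $y\in\Omega$, fix numbers $\sigma_y(u,v)\in[-1,1]$ with $\sigma_y(u,v)=-\sigma_y(v,u)$. These numbers do not depend on $\mathbf x$. Define
$$\xi_{y,t}=\sigma_y(X_t,X_{t+1})-\sigma_y(X_t,X'_{t+1}),\qquad M_y=\sum_{t=0}^{\ell-1}\xi_{y,t}.$$

**Proposition 3.10.** $\langle M_{X_\ell}\rangle\leqslant\sqrt{8\ell\ln N}$.

*Proof.* Fix $y$ and $\theta>0$, and put $M^{(t)}=\sum_{j<t}\xi_{y,j}$. For fixed $\mathbf x$, the two steps from $X_t$ are independent and identically distributed given the earlier steps. Exchanging them changes the sign of $\xi_{y,t}$. Hence
$$\big\langle e^{\theta M^{(t)}}\sinh(\theta\xi_{y,t})\big\rangle_{\mathbf x}=0$$
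for every $\mathbf x$, and the same identity holds for $\langle\cdot\rangle$.

By Lemma 3.8, $\langle\cdot\rangle$ is a true expectation. Since $|\xi_{y,t}|\leqslant2$,
$$\big\langle e^{\theta M^{(t+1)}}\big\rangle=\big\langle e^{\theta M^{(t)}}\cosh(\theta\xi_{y,t})\big\rangle\leqslant e^{2\theta^2}\big\langle e^{\theta M^{(t)}}\big\rangle .$$
Thus $\langle e^{\theta M_y}\rangle\leqslant e^{2\theta^2\ell}$ for each $y$. By Jensen's inequality,
$$e^{\theta\langle M_{X_\ell}\rangle}\leqslant\big\langle e^{\theta M_{X_\ell}}\big\rangle\leqslant\sum_y\big\langle e^{\theta M_y}\big\rangle\leqslant Ne^{2\theta^2\ell}.$$
Take $\theta=\sqrt{\ln N/(2\ell)}$. □

**Proposition 3.11.**
$$\mathbf E\sum_{\{u,v\}\in E(H)}\min\{f_u,f_v\}\sum_y\sigma_y(u,v)\big(\Lambda(v,y)-\Lambda(u,y)\big)\leqslant D\sqrt{\frac{2\ln N}\ell}.$$

*Proof.* Fix $\mathbf x$, and for $0\leqslant s\leqslant\ell$ define
$$\Gamma_s=\sum_{u,v,y}f_uP(u,v)\,\sigma_y(u,v)\,P^s(v,y).$$
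The terms with $u=v$ vanish because $\sigma_y(u,u)=0$. By (2) and the antisymmetry of $\sigma_y$, the expression inside $\mathbf E$ in the proposition equals
$$D\sum_{u,v,y}f_uP(u,v)\,\sigma_y(u,v)\,\Lambda(v,y)=\frac D{2\ell}\sum_{s=1}^\ell(\Gamma_{s-1}+\Gamma_s). \tag{3}$$

The measure $f$ is stationary, so $\langle\mathbf 1[X_t=u]\rangle_{\mathbf x}=f_u$ for every $t$. The Markov property then gives
$$\big\langle\sigma_{X_\ell}(X_t,X_{t+1})\big\rangle_{\mathbf x}=\Gamma_{\ell-t-1}.$$
Given $X_t$, the vertices $X'_{t+1}$ and $X_\ell$ are independent. Therefore
$$\big\langle\sigma_{X_\ell}(X_t,X'_{t+1})\big\rangle_{\mathbf x}=\sum_{u,v,y}f_uP(u,v)\,\sigma_y(u,v)\,P^{\ell-t}(u,y)=-\Gamma_{\ell-t}.$$
In the last equality we exchanged $u$ and $v$, using (2) and antisymmetry.

Summing over $t$ shows that (3) equals $\frac D{2\ell}\langle M_{X_\ell}\rangle_{\mathbf x}$ for every $\mathbf x$. Apply $\mathbf E$ and use Proposition 3.10. □

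*Proof of Lemma 3.3.* Choose $\sigma_y(u,v)=\operatorname{sign}(Q(v,y)-Q(u,y))$, with $\operatorname{sign}(0)=0$. These are fixed numbers, antisymmetric in $u$ and $v$. The left side of the lemma equals
$$\mathbf E\sum_{\{u,v\}\in E(H)}\sum_y\sigma_y(u,v)\big(f_v\Lambda(v,y)-f_u\Lambda(u,y)\big).$$
Put $\mu_{uv}=\min\{f_u,f_v\}$ and split
$$f_v\Lambda(v,y)-f_u\Lambda(u,y)=\mu_{uv}\big(\Lambda(v,y)-\Lambda(u,y)\big)+(f_v-\mu_{uv})\Lambda(v,y)-(f_u-\mu_{uv})\Lambda(u,y).$$
By Proposition 3.11, the first term contributes at most $D\sqrt{2\ln N/\ell}$ in total. By Lemma 3.7, the other two contribute, on each edge, at most
$$\mathbf E[f_v-\mu_{uv}]+\mathbf E[f_u-\mu_{uv}]=\mathbf E|f_u-f_v|.$$
By Proposition 3.9 and the last constraint of (LP), these quantities sum to at most $(2m-1)\phi$. □

**Putting It Together**

*Proof of Theorem 1.2.* The program (LP) is feasible. Indeed, the functional $\tilde{\mathbb E}h=\frac1Z\sum_ih(\mathbf 1_{\hat S_i})$ satisfies every constraint, because the sets $\hat S_i$ are disjoint. From here on, $\tilde{\mathbb E}$ denotes the solution found in step 1.

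By Lemma 3.1, $\sum_y\pi_u(y)\leqslant Zp_u\leqslant1$, so each $\pi_u$ is a probability vector. Step 2 discards a total mass of at most $\varepsilon/D$ from $Q$, by Lemma 3.2. Hence
$$\mathbb E\sum_y|A_y|=\sum_{u,y}\pi_u(y)\geqslant(1-\varepsilon)Z. \tag{4}$$

Discarding this mass increases the left side of Lemma 3.3 by at most $D\cdot\varepsilon/D=\varepsilon$. Together with (1) and the choice of $\ell$, this gives
$$\sum_{\{u,v\}\in E(H)}\sum_{y\in\Omega}|\pi_u(y)-\pi_v(y)|\leqslant(5\varepsilon+\varepsilon+\varepsilon)Z=7\varepsilon Z.$$
Including the label $*$ at most doubles this sum. By Fact 3.6, the expected number of edges whose endpoints get different labels is at most $14\varepsilon Z$. Each such edge leaves at most two of the sets $A_y$, so
$$\mathbb E\sum_y\partial A_y\leqslant28\varepsilon Z. \tag{5}$$

The sets $A_y$ are disjoint, and hence so are the sets $T_y$. Lemma 3.5 turns (4) and (5) into
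$$\mathbb E\sum_yw(T_y)\geqslant(1-29\varepsilon)Z,\qquad\mathbb E\sum_yw(T_y,\bar T_y)\leqslant28\varepsilon Z.$$
Since $A_y\subseteq R_y$, Lemmas 3.2 and 3.5 and (1) give
$$w(T_y)\leqslant2K/\tau\leqslant2DK(K/\phi)^\gamma.$$

It remains to bound the running time. The graph $H$ has at most $N(eD)^r$ connected sets of at most $r$ vertices, so there are $N^22^{O(\ell)}$ windows. A pseudo-expectation is specified by its values on the monomials contained in a window. Its nonnegativity is expressed by one linear inequality for each window and each assignment to that window. Thus (LP) has size $N^22^{O(\ell)}$.

To compute $Q$, expand it as in Lemma 3.7. There are $N2^{O(\ell)}$ terms, and each depends on $O(m\ell)$ bits of $\mathbf x$. Since $m\ell=O(\gamma\phi^{-2}\log N)$, the total time is $N^{O(1/\phi^2)}$. □

# 4 Small sets and $k$ sparse cuts

We first pass from a bound on the total boundary to a bound for each set.

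**Lemma 4.1.** *Under the hypothesis of Theorem 1.2, suppose that $\varepsilon=\phi/\gamma\leqslant1/120$. With probability at least $1/(4N)$, the output sets of expansion at most $112\varepsilon$ have total weight at least $Z/4$.*

*Proof.* Let
$$\Phi=\sum_j\Big(w(T_j)-\frac{w(T_j,\bar T_j)}{112\varepsilon}\Big).$$
Theorem 1.2 gives $\mathbb E\Phi\geqslant\frac34Z-\frac14Z=\frac12Z$. Since $\Phi\leqslant N$ always, we have $\Phi\geqslant Z/4$ with probability at least $Z/(4N)$. Sets of expansion greater than $112\varepsilon$ contribute negatively to $\Phi$. Each of the other sets contributes at most its weight. □

In the two proofs below, the algorithm tries every value of the unknown parameters $Z$ and $K$, skipping values for which (LP) is infeasible. It repeats each trial $O(N\log N)$ times and keeps the best outcome.

*Proof of Corollary 1.3.* We may assume $K\leqslant N$. If $\phi>\gamma/240$, output a vertex of minimum degree, whose expansion is $1\leqslant240\phi/\gamma$. If $K<1/\phi$, the given set has boundary less than one. It is then a union of connected components, and we output the lightest component.

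Otherwise, apply Lemma 4.1 to the given set alone, with $\gamma/2$ in place of $\gamma$. We obtain a set of expansion at most $224\phi/\gamma$ and weight at most $CK(K/\phi)^{\gamma/2}\leqslant CK^{1+\gamma}$. □

*Proof of Corollary 1.4.* If $\phi>\gamma/360$, output $k$ single vertices. If $\phi<1/N$, the $k$ optimal sets have no boundary, and we output $k$ connected components.

Otherwise, group the optimal sets by weight into dyadic classes. For some $K\leqslant N$, at least $k'=k/(2+\log_2N)$ of them have weight in $(K/2,K]$. Their total weight satisfies $Z\geqslant k'K/2$, and their total boundary is at most $\phi Z$.

Apply Lemma 4.1 to these sets, with $\gamma/3$ in place of $\gamma$. We obtain disjoint sets of expansion at most $336\phi/\gamma$ and total weight at least $Z/4$. Each has weight at most $CK(K/\phi)^{\gamma/3}\leqslant CKN^{2\gamma/3}$. Their number is therefore at least
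$$\frac{k}{8C\,(2+\log_2N)\,N^{2\gamma/3}}=\Omega\Big(\frac{\gamma k}{N^\gamma}\Big),$$
where we used $2+\log_2N=O(N^{\gamma/3}/\gamma)$. □

# 5 Partitions into small parts

*Proof of Corollary 1.5.* We may assume $K\leqslant N$. Apply Theorem 1.2 to the given partition, with $Z=N$. Make each vertex that is not covered by the output into a part of its own. Such a part has weight at most $K$, because the vertex belongs to some $S_i$.

The uncovered vertices have expected total weight at most $29\phi N/\gamma$, and this also bounds the expected total boundary of the new parts. Adding the bound $28\phi N/\gamma$ for the other parts gives $57\phi N/\gamma$. □
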